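\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\SQ}{{\mathcal S}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\de}{{\delta}}
\newcommand{\sa}{{\sigma}}
\newcommand{\iy}{{\infty}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\DPS}{DPS}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Constants in the PPT de Finetti Theorem]
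{Sharp Constants in the PPT de Finetti Theorem.
The Exact Rate of the Doherty--Parrilo--Spedalieri Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\de_{k,m,d}$ be the largest trace distance to the separable states
from a state on $\CC^m\otimes\CC^d$ that passes level $k$ of the
Doherty--Parrilo--Spedalieri hierarchy. Navascu\'es, Owari, and Plenio
proved that $\de_{k,m,d}=O(d^2/k^2)$. We show that this estimate is optimal
in both $k$ and $d$. As $k\to\iy$, the sequence $k^2\de_{k,m,d}$ converges
to the sharp constant in a problem on sums of squares of entire functions
of exponential type, and the limit is positive exactly when $md>6$.
Moreover, $\sup_m\de_{k,m,d}$ equals $\min\{1,d^2/k^2\}$ up to absolute
constant factors.
\end{abstract}
\maketitle

\section{Introduction}\label{S1}
\noindent
The Doherty--Parrilo--Spedalieri (DPS) hierarchy \cite{DPS} is the standard
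sequence of semidefinite tests for quantum entanglement. This paper
determines its rate of convergence. The method comes from approximation
theory. Ganzburg \cite{G} showed that normalized sharp constants in
multivariate polynomial inequalities tend to sharp constants for entire
functions of exponential type. We carry this passage over to sums of
squares of matrix polynomials.
\vspace{.12in}\\
\textbf{Notation.}
Let $m\ge2$, $d\ge2$, and $k\ge1$ be integers, and set $N:=2d-2$. Points of
$\CC^d$ are written as $y=(y_0,y')$ with $y'\in\CC^{d-1}$, and $\CC^{d-1}$
is identified with $\R^N$. The unit spheres of $\CC^d$ and $\R^N$ are
denoted by $\Sp$ and $S$, respectively, and $\sa$ is the normalized surface
measure on either of them. A dot denotes the real inner product. For
matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_1$ is the trace norm,
and $\preceq$ is the semidefinite order. The first positive zero of the
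Bessel function $J_\alpha$ is $j_\alpha$.

A \emph{state} is a positive semidefinite matrix of trace one. The set
$\Sep$ of \emph{separable} states on $\CC^m\otimes\CC^d$ is the convex hull
of the matrices $xx^*\otimes yy^*$ with $|x|=|y|=1$.

\begin{definition}\label{D1.1}
A state on $\CC^m\otimes\CC^d$ belongs to $\DPS_k$ if it is the partial
trace of a state on $\CC^m\otimes(\CC^d)^{\otimes k}$ that is supported on
$\CC^m\otimes\Sym^k(\CC^d)$ and remains positive semidefinite after
transposition of any number of the factors $\CC^d$ (the PPT conditions).
\end{definition}

To a Hermitian matrix $W$ on $\CC^m\otimes\CC^d$ we attach the $m\times m$
matrix polynomials
\[
M_W(y):=(I\otimes y)^*W(I\otimes y),\quad y\in\CC^d;\qquad
Q_W(z):=M_W(1,z),\quad z\in\R^N.
\]
The matrix $W$ is \emph{block positive} if $M_W(y)\succeq0$ for all $y$.
Let $\WW$ be the set of block positive $W$ such that
$(h-1)I\preceq W\preceq hI$ for some $h\in[0,1]$.

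Let $\PP_k$ be the space of restrictions to $\Sp$ of polynomials in
$(y,\bar y)$ of total degree at most $k$. For $R\ge0$, let $\BB_R$ be the
space of continuous functions of at most polynomial growth on $\R^N$ whose
spectrum (the support of the Fourier transform) lies in the ball
$|\xi|\le R$. By the Paley--Wiener--Schwartz theorem, these are the
restrictions of the entire functions on $\CC^N$ of spherical exponential type
at most $R$ that grow at most polynomially on $\R^N$. Elements of $\PP_k^m$
and $\BB_R^m$ are regarded as columns.

\begin{definition}\label{D1.2}
The cone $\Sigma_k$ consists of the finite sums $\sum_jg_jg_j^*$ with
$g_j\in\PP_k^m$. The cone $\SQ_R$ consists of the pointwise convergent
series $\sum_{j=1}^\iy G_jG_j^*$ with $G_j\in\BB_R^m$.
\end{definition}

The constants $C_1,C_2$ below are positive and absolute. The letter $C$
stands for a constant that may change from line to line and never depends
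on $k$ or $W$.
\vspace{.12in}\\
\textbf{De Finetti Type Inequalities.}
We study the two sharp constants
\begin{align}
\de_{k,m,d}&:=\max_{\rho\in\DPS_k}\ \min_{\rho'\in\Sep}\
\tfrac12\|\rho-\rho'\|_1,\label{E1.1}\\
E_{m,d}&:=\sup_{R>0}\ \sup_{W\in\WW}\
R^2\inf\{\de\ge0:\ Q_W+\de I\in\SQ_R\}.\label{E1.2}
\end{align}
The first is the error of the $k$th level of the hierarchy. It is also the
worst additive error made when $\max_{\rho\in\Sep}\tr(P\rho)$,
$0\preceq P\preceq I$, is replaced by the maximum over $\DPS_k$.

Doherty, Parrilo, and Spedalieri \cite{DPS} proved that $\de_{k,m,d}\to0$ as
$k\to\iy$. Symmetry of the extension alone gives the bound $O(d/k)$, by the
de Finetti theorem of Christandl, K\"onig, Mitchison, and Renner
\cite{CKMR}. Navascu\'es, Owari, and Plenio \cite{NOP} discovered in 2009
that the PPT conditions square this bound. They proved that
$\de_{k,m,d}\le(1-x_k)/2$, where $x_k$ is the largest zero of the Jacobi
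polynomial $P^{(d-2,\,k\bmod2)}_{\lfloor k/2\rfloor+1}$. In particular,
\begin{equation}\label{E1.3}
\limsup_{k\to\iy}k^2\de_{k,m,d}\le j_{d-2}^2.
\end{equation}
Fang and Fawzi \cite{FF} derived the quadratic rate from a general theorem
on matrix polynomials on the sphere. Their estimate gives, for all $k,m,d$,
\begin{equation}\label{E1.4}
\de_{k,m,d}\le C_2\min\{1,d^2/k^2\}.
\end{equation}
Neither paper decides whether this rate is the true one.

Much less is known from below. If $md\le6$, then $\de_{k,m,d}=0$ for all
$k$, by the Horodecki criterion \cite{HHH}. If $md>6$, Fawzi \cite{F} proved
that $\Sep$ is not a linear image of a spectrahedron. This implies
$\de_{k,m,d}>0$ for all $k$, but gives no rate. For $m=d$, Harrow,
Natarajan, and Wu \cite{HNW} showed that a constant error persists up to a
level that is almost logarithmic in $d$. We know of no earlier result that
excludes a rate $o(k^{-2})$ in a fixed dimension, or that shows the factor
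$d^2$ in \eqref{E1.4} to be necessary. Rates for the related hierarchies for
scalar polynomials are collected in \cite{LS,TB}.
\vspace{.12in}\\
\textbf{Main Results and Remarks.}
The first theorem settles the dependence on $k$ for every pair of
dimensions.

\begin{theorem}\label{T1.3}
For all $m,d\ge2$ the following limit exists, and
\begin{equation}\label{E1.5}
\lim_{k\to\iy}k^2\de_{k,m,d}=E_{m,d}\le j_{d-5/2}^2.
\end{equation}
Moreover, $E_{m,d}>0$ if and only if $md>6$.
\end{theorem}

The second theorem shows that \eqref{E1.4} is optimal in $k$ and $d$
jointly.

\begin{theorem}\label{T1.4}
For every $d\ge2$ there is $m_0(d)$ such that for all $m\ge m_0(d)$ and all
$k\ge1$,
\begin{equation}\label{E1.6}
C_1\min\{1,d^2/k^2\}\le\de_{k,m,d}\le C_2\min\{1,d^2/k^2\}.
\end{equation}
\end{theorem}

Together they give the next statement.

\begin{corollary}\label{C1.5}
We have $C_1d^2\le\sup_mE_{m,d}\le j_{d-5/2}^2$. For $0<\varepsilon<C_1$,
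the least level of the hierarchy that guarantees accuracy $\varepsilon$ for
all $m$ is $d/\sqrt\varepsilon$, up to absolute constant factors.
\end{corollary}

\begin{remark}\label{R1.6}
Since $j_{d-5/2}<j_{d-2}$, the constant in \eqref{E1.3} is never sharp. For
$d=2$ relation \eqref{E1.5} replaces $5.78\ldots$ by $\pi^2/4$, and for
$d=3$ it replaces $14.68\ldots$ by $\pi^2$.
\end{remark}

\begin{remark}\label{R1.7}
Some versions of the hierarchy impose only part of the PPT conditions, or
only permutation invariance of the extension. Their feasible sets contain
$\DPS_k$, so our lower bounds apply to them. Also, for $W\in\WW$ the function
$M_W$ is a matrix quadratic form in $2d$ real variables with
$0\preceq M_W\preceq I$ on $\Sp$. By Lemma \ref{L2.1}(c),
Theorem \ref{T1.4} therefore shows that the rate of \cite{FF} for matrix
polynomials on the sphere is optimal already for quadratic forms.
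\end{remark}

\begin{remark}\label{R1.8}
The upper bound in \eqref{E1.6} is the known estimate \eqref{E1.4}. Our
proof of the lower bound gives a very small $C_1$ and no explicit $m_0(d)$.
In particular, it does not determine the growth of $E_{d,d}$.
\end{remark}

Sections \ref{S2} and \ref{S3} contain the lemmas, and the two theorems are
proved in Sections \ref{S4} and \ref{S5}. The proof of \eqref{E1.5} follows
the scheme of \cite{G}. One inequality comes from approximating plane waves
by polynomials. The other comes from a sine substitution and compactness of
families of entire functions. The same substitution reduces
Theorem \ref{T1.4} to a problem in degree proportional to $d$, which we solve
with free semicircular operators.

Several other ideas are borrowed. Diagonal rescaling was used to defeat a
fixed level of a hierarchy by Reznick \cite{Re}; see also \cite{DPS}.
Stengle \cite{St} and Baldi and Slot \cite{BS} obtained lower bounds for
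scalar certificates from polynomial inequalities near a zero. The density in
Lemma \ref{L3.1} is a free analogue of the pseudo-calibration of Barak et al.\
\cite{BHK}, where positivity is likewise proved by an approximate
factorization.

\section{Properties of Sums of Squares and Entire Functions}\label{S2}
\noindent
The first lemma is the known duality between the hierarchy and sums of
squares (see \cite{DPS,FF}), in the form that we need.

\begin{lemma}\label{L2.1}
(a) The cone $\Sigma_k$ is closed.\\
(b) $M_W\in\Sigma_k$ if and only if $\tr(W\rho)\ge0$ for all
$\rho\in\DPS_k$.\\
(c) $\de_{k,m,d}$ is the least $\de\ge0$ such that $M_W+\de I\in\Sigma_k$
for all $W\in\WW$. It is nonincreasing in $k$ and nondecreasing in $m$.
\end{lemma}

\begin{proof}
(a) An element $F\in\Sigma_k$ has a positive semidefinite Gram matrix with
respect to an orthonormal basis of $\PP_k^m$. The trace of this matrix is
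$\int\tr F\,d\sa$. So the Gram matrices of a convergent sequence are
bounded, and (a) follows.

(b) For a Hermitian $Z$ on $\CC^m\otimes(\CC^d)^{\otimes k}$, put
$M_Z(y):=(I\otimes y^{\otimes k})^*Z(I\otimes y^{\otimes k})$. By
polarization, we may identify $M_Z$ with the compression of $Z$ to
$\CC^m\otimes\Sym^k(\CC^d)$. Let $\mathcal C$ be the convex cone generated by
the compressions of positive semidefinite matrices and of their partial
transposes in the factors $\CC^d$. The extensions in
Definition \ref{D1.1} generate the dual cone of $\mathcal C$. As a cone of
functions, $\mathcal C$ is generated by the products $gg^*$, where $g$ is
homogeneous of degree $j$ in $y$ and of degree $k-j$ in $\bar y$, with
$0\le j\le k$.

We claim that $\mathcal C$ consists of all $F\in\Sigma_k$ that are invariant
under $y\mapsto e^{i\varphi}y$. Indeed, averaging $gg^*$ over $\varphi$
gives $\sum_ng_ng_n^*$, where $g_n(e^{i\varphi}y)=e^{in\varphi}g_n(y)$.
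After its monomials are multiplied by powers of $|y|^2$, each $g_n$ is
bihomogeneous of total degree $k$ or $k-1$. In the latter case we use
$g_ng_n^*=\sum_i(y_ig_n)(y_ig_n)^*$. Thus $\mathcal C$ is closed by (a), and
(b) is the bipolar theorem applied to $Z=W\otimes I$.

(c) Put $h(P):=\max_{\rho\in\Sep}\tr(P\rho)$. The minimax theorem gives
\[
\de_{k,m,d}=\max_{0\preceq P\preceq I}\ \max_{\rho\in\DPS_k}
\big(\tr(P\rho)-h(P)\big).
\]
The elements of $\WW$ are exactly the matrices $hI-P$ with
$0\preceq P\preceq I$ and $h(P)\le h\le1$. So the first assertion follows
from (b). Monotonicity follows from $\Sigma_k\subseteq\Sigma_{k+1}$ and from
padding $W$ with zeros.
\end{proof}

A small polynomial error can be absorbed without raising the degree.

\begin{lemma}\label{L2.2}
Let $F$ be a Hermitian matrix function with entries in $\PP_{2k}$, and let
$\|F(y)\|\le a$ on $\Sp$. Then $F+aD_kI\in\Sigma_k$, where
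$D_k:=\dim\PP_{2k}\le(2k+1)^{2d}$.
\end{lemma}

\begin{proof}
The reproducing kernel of $\PP_{2k}$ in $L_2(\sa)$ is $\kappa(x\cdot y)$,
where $\kappa$ is a real polynomial of degree at most $2k$ and
$|\kappa|\le\kappa(1)=D_k$ on $[-1,1]$. By Luk\'acs' theorem
\cite[Theorem 1.21.1]{Sz}, $D_k\pm\kappa(t)$ has the form
$p(t)^2+(1-t^2)q(t)^2$ with $\deg p\le k$ and $\deg q\le k-1$. For fixed
$x\in\Sp$, the function $1-(x\cdot y)^2$ is a sum of squares of linear forms
on $\Sp$. Hence $D_k\pm\kappa(x\cdot y)$ is a sum of squares of real
elements of $\PP_k$. It remains to apply Lemma \ref{L2.1}(a) to the identity
\[
F(y)+aD_kI=\frac12\sum_\pm\int_\Sp
\big(aI\pm F(x)\big)\big(D_k\pm\kappa(x\cdot y)\big)\,d\sa(x).\qedhere
\]
\end{proof}

The next two lemmas concern the cones $\SQ_R$.

\begin{lemma}\label{L2.3}
Let $Q_n\in\SQ_{R_n}$, where $R_n\to R\ge0$ and
$\|Q_n(z)\|\le C(1+|z|)^2$ for all $n$ and $z$. If $Q_n\to Q$ pointwise,
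then $Q\in\SQ_R$.
\end{lemma}

\begin{proof}
Write $Q_n=\sum_jG_{n,j}G_{n,j}^*$ and set
$K_n(z,w):=\sum_jG_{n,j}(z)G_{n,j}(w)^*$. By the Cauchy--Schwarz inequality
this series converges, and its partial sums are bounded in norm by
$C(1+|z|)(1+|w|)$. Their spectra lie in one compact subset of $\R^{2N}$.
Hence they, and by dominated convergence the $K_n$, are reproduced by
convolution with one Schwartz function. So the $K_n$ are locally
equicontinuous, and a subsequence converges locally uniformly to a
continuous positive semidefinite kernel $K$. We have $K(z,z)=Q(z)$. By
dominated convergence, the entries of $K(\cdot,w)$ belong to $\BB_R$.

Let $\{G_j\}$ be an orthonormal basis of the separable Hilbert space of
$\CC^m$-valued functions with reproducing kernel $K$. Then
$Q=\sum_jG_jG_j^*$. Each $G_j$ is a limit in norm of linear combinations of
columns of the functions $K(\cdot,w)$. Convergence in norm implies uniform
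convergence with the weight $(1+|z|)^{-1}$. Therefore $G_j\in\BB_R^m$.
\end{proof}

\begin{lemma}\label{L2.4}
If $W\in\WW$ and $R>0$, then $Q_W+j_{d-5/2}^2R^{-2}I\in\SQ_R$.
\end{lemma}

\begin{proof}
We factor exactly in one variable and convolve in the others. Write
$z=(x,t)\in\R^{N-1}\times\R$. A matrix polynomial of degree at most two that
is positive semidefinite on $\R$ has a factorization with linear factors
(the matrix Fej\'er--Riesz theorem, see \cite[Ch.~6]{RR}). Thus
\[
Q_W(x,t)=\big(A(x)+tB(x)\big)\big(A(x)+tB(x)\big)^*.
\]
The matrices $A(x)$ and $B(x)$ are locally bounded. They may be chosen
semialgebraic in $x$, and hence measurable.

Let $\psi$ be the unitary Fourier transform of the normalized first
Dirichlet eigenfunction of the ball of radius $R$ in $\R^{N-1}$, extended by
zero. Then $|\psi|^2$ is an even probability density, and
$\int|v|^2|\psi(v)|^2dv=j_{d-5/2}^2R^{-2}$ because $(N-1)/2-1=d-5/2$.
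The quadratic part of $Q_W(z)$ is $M_W(0,z)\preceq|z|^2I$. Consequently,
\begin{equation}\label{E2.1}
\int_{\R^{N-1}}|\psi(x-v)|^2Q_W(v,t)\,dv=Q_W(x,t)+\Gamma,
\end{equation}
where $\Gamma\preceq j_{d-5/2}^2R^{-2}I$ is a constant matrix.

Take an orthonormal basis $\{e_j\}$ of $L_2(\R^{N-1})$ consisting of real
functions with compact support. By Parseval's identity, the left side of
\eqref{E2.1} equals $\sum_j\Phi_j\Phi_j^*$, where
\[
\Phi_j(x,t):=\big(\psi*(Ae_j)\big)(x)+t\,\big(\psi*(Be_j)\big)(x).
\]
The columns of $\Phi_j$ belong to $\BB_R^m$. Constant positive semidefinite
matrices belong to $\SQ_R$, so the lemma follows.
\end{proof}

We now pass from entire functions to polynomials. For $r>0$ let
$\Omega_r:=\{y\in\Sp:|y'|<r|y_0|\}$.

\begin{lemma}\label{L2.5}
For every $\eta\in(0,1)$ there is $r>0$ with the following property. Let
$\chi\in C^\iy(\Sp)$ have support in $\Omega_r$, let
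$R+1\le k/(1+\eta)^2$, and let $G_j\in\BB_R^m$ satisfy
$\sum_j|G_j(z)|^2\le2m(1+|z|^2)$. Put $f_j(y):=\chi(y)G_j(y'/y_0)$, and let
$p_j$ be the orthogonal projection of $f_j$ onto $\PP_k^m$. Then for every
$n\in\N$,
\begin{equation}\label{E2.2}
\sup_{y\in\Sp}\Big(\sum_j|f_j(y)-p_j(y)|^2\Big)^{1/2}
\le C(n,\eta,\chi,m,d)\,k^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
Fix a Schwartz function $\phi\in\BB_1$ with $\phi(0)=1$. The differential of
the map $z(y):=y'/y_0$ on $\Sp$ has norm one at the points with $y'=0$.
Choose $r$ so that this norm is at most $1+\eta$ on $\Omega_r$, and so that
$\phi(z)\ne0$ for $|z|\le r$.
\vspace{.12in}\\
\textbf{Step 1.} We begin with plane waves. Let $a$ be a fixed smooth
function with support in $\Omega_r$, and let $\varphi(y):=\xi\cdot z(y)$,
where $|\xi|\le R+1$. Let $Z$ be a spherical harmonic of degree $l>k$, so
that $\Delta Z=-\lambda Z$ with $\lambda=l(l+2d-2)$. On the support of $a$
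we have $|\nabla\varphi|\le l/(1+\eta)$, and all derivatives of $\varphi$
are $O(l)$. With $b:=a/(\lambda-|\nabla\varphi|^2)$ we get
\[
(\Delta+\lambda)(be^{i\varphi})=(a+Ta)e^{i\varphi},\qquad
Ta:=\Delta b+2i\nabla\varphi\cdot\nabla b+i(\Delta\varphi)b.
\]
The left side is orthogonal to $Z$. Hence
$\int ae^{i\varphi}\bar Z\,d\sa=-\int(Ta)e^{i\varphi}\bar Z\,d\sa$. The
differential operator $T$ does not enlarge supports, and its coefficients
and all their derivatives are $O(1/l)$. Iteration shows that the component
of degree $l$ of $ae^{i\varphi}$ has $L_2$-norm $O(l^{-n})$ for every $n$.
The uniform norm of a spherical harmonic of degree $l$ exceeds its
$L_2$-norm by at most a factor $Cl^{d}$. Summing over $l>k$, we see that
$ae^{i\varphi}$ differs from its projection onto $\PP_k$ by $O(k^{-n})$ for
every $n$, uniformly in $y$ and $\xi$.
\vspace{.12in}\\
\textbf{Step 2.} The function $(\phi G_j)_j$ with values in $\ell_2(\CC^m)$
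has $L_1$-norm at most $C$. By Fourier inversion,
\[
\phi(z)G_j(z)=\int_{|\xi|\le R+1}c_j(\xi)e^{i\xi\cdot z}\,d\xi,\qquad
\sum_j|c_j(\xi)|^2\le C.
\]
Apply Step 1 with $a(y)=\chi(y)/\phi(z(y))$ and use Minkowski's inequality.
The domain of integration has volume $O(k^N)$, so \eqref{E2.2} follows.
\end{proof}

For the opposite passage we use a radial form of the sine substitution of
\cite{G}:
\[
Y(z):=\Big(\cos|z|,\ \frac{\sin|z|}{|z|}\,z\Big)\in\Sp,\qquad z\in\R^N.
\]
Thus $Y(\theta u)=(\cos\theta,u\sin\theta)$ for $\theta\in\R$ and $u\in S$.
We also need the following probability measure on $\R$ and its second
moment:
\begin{equation}\label{E2.3}
d\nu(t):=\frac3{2\pi}\Big(\frac{\sin t}t\Big)^4dt,\qquad
\int_\R t^2\,d\nu(t)=\frac34.
\end{equation}
From now on $\|\cdot\|_2$ is the norm of a vector function in $L_2(S,\sa)$,
and $\Pi_L$ is the orthogonal projection onto the polynomials of degree at
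most $L$ on $S$.

\begin{lemma}\label{L2.6}
Let $g\in\PP_k^m$ and $g_\theta(u):=g(Y(\theta u))$, $u\in S$.\\
(a) $g\circ Y\in\BB_k^m$.\\
(b) If $L\in\N$ and $ks\ge1$, then
\begin{equation}\label{E2.4}
\|g_s-\Pi_Lg_s\|_2^2\le4ks\Big(\frac{9ks}L\Big)^{2L}
\int_\R\|g_{st}\|_2^2\,d\nu(t).
\end{equation}
\end{lemma}

\begin{proof}
(a) The functions $\cos|z|$ and $\sin|z|/|z|$ belong to $\BB_1$. So the real
coordinates of $Y$ belong to $\BB_1$, and a product of at most $k$ of them
belongs to $\BB_k$.

(b) A monomial of degree $j$ in $(y',\bar y')$ contributes to $g_\theta$ a
polynomial of degree $j$ in $u$ with the factor $\sin^j\theta$. Hence
$q(\theta):=g_\theta-\Pi_Lg_\theta$ is an $L_2$-valued trigonometric
polynomial of degree at most $k$ with a zero of order greater than $L$ at
the origin. The function $f(t):=q(st)(\sin t/t)^2$ has the same zero, and
its spectrum lies in $[-3ks,3ks]$. By Fourier inversion, the Cauchy--Schwarz
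inequality, and Plancherel's theorem,
\[
\sup_t\|f^{(L)}(t)\|_2^2
\le(3ks)^{2L}\,\frac{3ks}\pi\int_\R\|f(t)\|_2^2\,dt
\le2ks\,(3ks)^{2L}\int_\R\|g_{st}\|_2^2\,d\nu(t).
\]
Taylor's formula gives $\|f(1)\|_2\le\sup_t\|f^{(L)}(t)\|_2/L!$. Since
$L!\ge(L/3)^L$ and $\sin^41>1/2$, we obtain \eqref{E2.4}.
\end{proof}

\section{Construction of a Matrix Density}\label{S3}
\noindent
Here we construct a linear matrix function $H$ of norm at most one on $S$,
and a matrix density that gives $H$ a mean value of at least five. Such a
density cannot be positive. Nevertheless, it is almost positive on
polynomials of degree up to a fixed multiple of $N$.

\begin{lemma}\label{L3.1}
Let $L\in\N$ and $L\le2^{-115}N$. There are an integer $m$, Hermitian
$m\times m$ matrices $X_1,\ldots,X_N$, and a continuous Hermitian matrix
function $\mu$ on $S$ such that, with $H(u):=\sum_iu_iX_i$ and
$\tau:=m^{-1}\tr$,
\begin{gather}
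\max_{u\in S}\|H(u)\|\le1,\qquad\Big\|\sum_iX_i^2\Big\|\le\frac NL,\qquad
\max_{u\in S}\|\mu(u)\|\le2^{43L},\label{E3.1}\\
\int_S\tau(\mu)\,d\sa=1,\qquad\int_S\tau(\mu H)\,d\sa\ge5,\label{E3.2}
\end{gather}
and every $\CC^m$-valued polynomial $p$ of degree at most $L$ satisfies
\begin{equation}\label{E3.3}
\int_Sp^*\mu p\,d\sa\ge-\tfrac12\|p\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
In Steps 1 and 2 we obtain these relations, with room to spare, for
operators on an infinite-dimensional space. Step 3 replaces the operators by
matrices.
\vspace{.12in}\\
\textbf{Step 1.} Let $\mathcal F=\bigoplus_{j\ge0}(\CC^N)^{\otimes j}$ be
the full Fock space, and let $\mathcal K:=\mathcal F^{\otimes L}$. In this
step $\tau$ denotes the state given by the tensor product of the vacuum
vectors. For $1\le i\le N$ and $1\le a\le L$, let $\ell_{i,a}$ be the left
creation operator of the $i$th basis vector in the $a$th factor. Operators
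in different factors commute, and
\begin{equation}\label{E3.4}
\ell_{i,a}^*\ell_{j,a}=\de_{ij}I,\qquad
\sum_i\ell_{i,a}\ell_{i,a}^*\preceq I.
\end{equation}
Put $x_{i,a}:=\ell_{i,a}+\ell_{i,a}^*$. For $u\in S$, put
$\ell_a(u):=\sum_iu_i\ell_{i,a}$ and $x_a(u):=\sum_iu_ix_{i,a}$. Then
$\ell_a(u)$ is an isometry.

Define the Chebyshev polynomials of the second kind by $U_0=1$, $U_1(x)=x$,
and $U_{j+1}(x)=xU_j(x)-U_{j-1}(x)$. Induction on $j$ gives
\begin{equation}\label{E3.5}
U_j(x_a(u))=\sum_{b+c=j}\ell_a(u)^b\,\big(\ell_a(u)^*\big)^c.
\end{equation}
For $\gamma\in\Z_+^L$ write $|\gamma|=\sum_a\gamma_a$, and set
\begin{equation}\label{E3.6}
X_i:=\frac1{3L}\sum_{a=1}^Lx_{i,a},\qquad
\mu(u):=\sum_{|\gamma|\le4L}16^{|\gamma|}\prod_{a=1}^LU_{\gamma_a}(x_a(u)).
\end{equation}
By \eqref{E3.5} we have $\tau(U_j(x_a(u)))=\de_{j0}$ and
$\tau(U_j(x_a(u))x_a(u))=\de_{j1}$. Therefore, for all $u\in S$,
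\begin{equation}\label{E3.7}
\tau(\mu(u))=1,\qquad\tau(\mu(u)H(u))=16/3,\qquad\|H(u)\|\le2/3.
\end{equation}
Formula \eqref{E3.5} also yields
\begin{equation}\label{E3.8}
\mu(u)=\sum_{b+c\le4L}B_b(u)^*B_c(u),\qquad
B_b(u):=16^b\sum_{|\beta|=b}\ \prod_{a=1}^L\big(\ell_a(u)^*\big)^{\beta_a}.
\end{equation}
There are $\binom{5L}L\le2^{5L}$ multi-indices with $|\beta|\le4L$, so
\begin{equation}\label{E3.9}
\|\mu(u)\|\le\big(16^{4L}2^{5L}\big)^2=2^{42L}.
\end{equation}

Next let $V_i:=\sum_a\ell_{i,a}$. By \eqref{E3.4}, each row
$(\ell_{1,a},\ldots,\ell_{N,a})$ is a contraction, so
$\|\sum_i\ell_{i,a}\ell_{i,a'}^*\|\le1$ for all $a,a'$. Hence
$\|\sum_iV_iV_i^*\|\le L^2$. Using commutativity for $a\ne a'$, we also get
$\|\sum_iV_i^*V_i\|\le NL+L^2$. Since
$(V_i+V_i^*)^2\preceq2V_i^*V_i+2V_iV_i^*$,
\begin{equation}\label{E3.10}
\Big\|\sum_iX_i^2\Big\|\le\frac{2(NL+2L^2)}{9L^2}\le\frac{2N}{3L}.
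\end{equation}
\textbf{Step 2.} We show that every $\mathcal K$-valued polynomial $p$ of
degree at most $L$ satisfies
\begin{equation}\label{E3.11}
\int_S\langle\mu p,p\rangle\,d\sa\ge-\tfrac14\|p\|_2^2.
\end{equation}
Multiplication by $u_i$ on $L_2(S)$ splits as $u_i^++u_i^-$, where $u_i^\pm$
changes the degree of a spherical harmonic by $\pm1$ and $(u_i^+)^*=u_i^-$.
For a homogeneous harmonic polynomial $Z$ of degree $l$,
\[
u_i^-Z=\frac{\partial_iZ}{2l+N-2},\qquad
\sum_i\|\partial_iZ\|_2^2=l(2l+N-2)\|Z\|_2^2.
\]
So $\sum_iu_i^+u_i^-$ acts on harmonics of degree $l$ as the scalar
$l/(2l+N-2)\le l/N$. Also $\sum_i(u_i^+u_i^-+u_i^-u_i^+)=I$, because
$\sum_iu_i^2=1$.

On $L_2(S)\otimes\mathcal K$, multiplication by $\ell_a(u)^*$ equals
$A_a^++A_a^-$, where $A_a^\pm:=\sum_iu_i^\pm\otimes\ell_{i,a}^*$. By
\eqref{E3.4},
\[
A_a^\pm(A_a^\pm)^*=\sum_iu_i^\pm u_i^\mp\otimes I.
\]
Thus $\|A_a^-\|\le1$, while on polynomials of degree less than $5L$ the norm
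of $A_a^+$ is at most
\[
\vartheta:=(5L/N)^{1/2}\le2^{-56}.
\]

Let $b\le4L$. Each of the at most $2^{b+L}$ products in $B_b$ expands into
$2^b$ words in the operators $A_a^\pm$. A word with $n_+$ raising and $n_-$
lowering factors annihilates $p$ unless $n_-\le n_++L$, that is, unless
$n_+\ge(b-L)/2$. Therefore
\begin{equation}\label{E3.12}
\|B_bp\|_2\le2^L\,64^b\,\vartheta^{(b-L)/2}\|p\|_2.
\end{equation}
By \eqref{E3.8},
\[
\int_S\langle\mu p,p\rangle\,d\sa=\Big\|\sum_{b=0}^{4L}B_bp\Big\|_2^2
-\sum_{\substack{b,c\le4L\\b+c>4L}}\int_S\langle B_cp,B_bp\rangle\,d\sa.
\]
The last sum has at most $16L^2\le16^L$ terms. By \eqref{E3.12}, each has
modulus at most $4^L64^{8L}\vartheta^L\|p\|_2^2$. So the modulus of the sum
is at most $(2^{54}\vartheta)^L\|p\|_2^2\le\frac14\|p\|_2^2$. This proves
\eqref{E3.11}.
\vspace{.12in}\\
\textbf{Step 3.} For fixed $a$, the operators $x_{1,a},\ldots,x_{N,a}$ form
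a free semicircular system, and the vacuum state is a faithful trace on the
unital $C^*$-algebra $\mathcal A$ that they generate \cite[Sect.~2.6]{VDN}.
We use the following theorem of Haagerup and Thorbj{\o}rnsen
\cite[Theorem 9.1]{HT}.

\emph{Let $P$ be a polynomial in $N$ noncommuting variables with
coefficients in a unital exact $C^*$-algebra $\mathcal D$. As $n\to\iy$, the
norm of $P$ evaluated at $N$ independent normalized $n\times n$ GUE matrices
converges almost surely to its norm in
$\mathcal D\otimes_{\min}\mathcal A$ at the semicircular system.}

The normalized traces of monomials in these matrices also converge almost
surely to their values in $\mathcal A$ \cite[Theorem 5.4.2]{AGZ}. The
algebra $\mathcal A$ lies in the nuclear Cuntz--Toeplitz algebra, so it is
exact. So are minimal tensor products of copies of $\mathcal A$ and of matrix
algebras; see \cite{BO}.

Consider a finite list of polynomials in the $x_{i,a}$ with matrix
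coefficients. Their operator norms are the minimal tensor norms. We apply
the theorem to the $L$th factor, with all other factors included in
$\mathcal D$, then to the $(L-1)$st factor, and so on. This replaces the
$x_{i,a}$ by Hermitian matrices acting in the $a$th factor of a space
$\CC^m=\CC^{n_1}\otimes\cdots\otimes\CC^{n_L}$. The norms of the listed
polynomials and the traces of finitely many given monomials change by as
little as we please. Define the matrices $X_i$ and $\mu(u)$ by \eqref{E3.6}.

It remains to see that a finite list suffices. We include the $x_{i,a}$
themselves, so that the matrices have norm at most $3$. Then $H$ and $\mu$
have Lipschitz constants independent of the choice of matrices, and it is
enough to list their values on a sufficiently fine finite net in $S$. We
also list $\sum_iX_i^2$. Finally, let $\{\phi_j\}$ be an orthonormal basis
of the polynomials of degree at most $L$ on $S$, and let
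$\Xi:=\big(\int_S\bar\phi_i\phi_j\,\mu\,d\sa\big)_{i,j}$. Inequality
\eqref{E3.11} says that $\Xi\succeq-\frac14I$. Thus
$\|cI-\Xi\|\le c+\frac14$ for the number $c:=\|\Xi\|$, and we list
$cI-\Xi$.

Now \eqref{E3.7} and \eqref{E3.9}--\eqref{E3.11} hold for the matrices with
arbitrarily small errors. Dividing $\mu$ by $\int_S\tau(\mu)\,d\sa$, which
is arbitrarily close to one, we obtain \eqref{E3.1}--\eqref{E3.3}.
\end{proof}

\section{Proof of Theorem \ref{T1.3}}\label{S4}
\noindent
We write $\de_k:=\de_{k,m,d}$ and $E:=E_{m,d}$. Lemma \ref{L2.4} gives
$E\le j_{d-5/2}^2$. Our first goal is the inequality
\begin{equation}\label{E4.1}
\limsup_{k\to\iy}k^2\de_k\le E.
\end{equation}
Fix $\eta\in(0,1)$ and take $r$ from Lemma \ref{L2.5}. Choose finitely many
real functions $\chi_i\in C^\iy(\Sp)$ with $\sum_i\chi_i^2=1$, each supported
in a unitary image of $\Omega_r$. Set
\[
R:=k/(1+\eta)^2-1,\qquad\de:=(E+\eta)R^{-2},
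\]
and let $k$ be so large that $R>0$ and $\de\le1$.

Let $W\in\WW$ and fix $i$. The classes $\WW$ and $\PP_k$ are invariant under
unitary changes of $y$, so we may use coordinates in which $\chi_i$ is
supported in $\Omega_r$. By \eqref{E1.2}, $Q_W+\de I\in\SQ_R$. Linear
functions belong to $\BB_R$, so we can write
\[
Q_W(z)+\de(1+|z|^2)I=\sum_jG_j(z)G_j(z)^*,\qquad G_j\in\BB_R^m.
\]
Taking traces, we get $\sum_j|G_j(z)|^2\le2m(1+|z|^2)$. For $y\in\Omega_r$
and $z=y'/y_0$ we have $M_W(y)=|y_0|^2Q_W(z)$ and $|y_0|^2(1+|z|^2)=1$.
Hence
\[
\chi_i^2\,(M_W+\de I)=\sum_jf_jf_j^*,\qquad
f_j(y):=\chi_i(y)\,|y_0|\,G_j(y'/y_0).
\]
Apply Lemma \ref{L2.5} with $\chi=\chi_i|y_0|$. The series
$F_i:=\sum_jp_jp_j^*$ belongs to $\Sigma_k$ by Lemma \ref{L2.1}(a). It
differs from $\chi_i^2(M_W+\de I)$ by $O(k^{-2d-3})$, uniformly in $y$ and
$W$.

Thus $F:=M_W+\de I-\sum_iF_i$ has entries in $\PP_{2k}$ and uniform norm
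$O(k^{-2d-3})$. By Lemma \ref{L2.2},
\[
M_W+(\de+Ck^{-3})I\in\Sigma_k\qquad\text{for all }W\in\WW.
\]
Lemma \ref{L2.1}(c) now gives $\limsup k^2\de_k\le(1+\eta)^4(E+\eta)$, and
\eqref{E4.1} follows as $\eta\to0$.

We turn to the inequality
\begin{equation}\label{E4.2}
E\le\lambda:=\liminf_{k\to\iy}k^2\de_k.
\end{equation}
Note that $\lambda<\iy$ by \eqref{E4.1}. Fix $W\in\WW$ and $R>0$. For
$k\ge R$ put $s:=R/k$ and
\[
W_s:=(I\otimes D)W(I\otimes D),\qquad D:=\operatorname{diag}(s,1,\ldots,1).
\]
Then $M_{W_s}(y)=M_W(sy_0,y')$, and $W_s\in\WW$ because $D^2\preceq I$. By
Lemma \ref{L2.1}(c), $M_{W_s}+\de_kI=\sum_jg_jg_j^*$ with $g_j\in\PP_k^m$.
We substitute $y=Y(sz)$ and divide by $s^2$. By Lemma \ref{L2.6}(a), the
functions $g_j(Y(sz))$ belong to $\BB_R^m$. Hence
\[
M_W\Big(\cos(s|z|),\ \frac{\sin(s|z|)}{s|z|}\,z\Big)
+\frac{k^2\de_k}{R^2}\,I\in\SQ_R.
\]
Along a sequence of $k$ with $k^2\de_k\to\lambda$, these functions are
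bounded by $C(1+|z|)^2$ and converge pointwise to $Q_W+\lambda R^{-2}I$. By
Lemma \ref{L2.3} the limit belongs to $\SQ_R$. This proves \eqref{E4.2}, and
with it \eqref{E1.5}.

It remains to decide when $E=0$. If $md\le6$, then $\de_k=0$ by \cite{HHH},
so $E=0$. Conversely, suppose that $E=0$, and let $W\in\WW$. Then
$Q_W+n^{-1}I\in\SQ_{1/n}$ for all $n$, so $Q_W\in\SQ_0$ by
Lemma \ref{L2.3}. Functions in $\BB_0$ are polynomials. Those in a
representation of $Q_W$ grow at most linearly, so they are affine.

Every block positive matrix is a positive multiple of an element of $\WW$.
Therefore $W$ is block positive if and only if $Q_W$ has a positive
semidefinite Gram matrix with respect to a basis of the affine maps
$\R^N\to\CC^m$. So the cone of block positive matrices is a linear image of
a spectrahedron. The same is then true of its dual cone \cite{GN}, which is
the cone generated by $\Sep$, and hence of $\Sep$ itself. By Fawzi's theorem
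\cite{F}, this forces $md\le6$.\hfill$\Box$

\section{Proof of Theorem \ref{T1.4}}\label{S5}
\noindent
In view of \eqref{E1.4}, only the lower bound needs proof. By the
monotonicity in Lemma \ref{L2.1}(c), it suffices to find for each $d$ one
value of $m$ such that
\begin{equation}\label{E5.1}
\de_{k,m,d}\ge C_1d^2/k^2\qquad\text{for all }k\ge d.
\end{equation}
Let $L:=\lfloor2^{-115}N\rfloor$. There are only finitely many $d$ with
$L<2^{48}$, and for them we take $m=4$. Theorem \ref{T1.3} and monotonicity
in $k$ give $\inf_kk^2\de_{k,4,d}>0$, which is enough.

Suppose now that $L\ge2^{48}$. Take $m$, $X_i$, and $\mu$ from
Lemma \ref{L3.1}; they do not depend on $k$. For $k\ge d$ set
\[
s:=2^{-48}L/k,\qquad\text{so that}\quad ks\ge1,\quad s\le1/2.
\]
We shall construct a block positive matrix $W$ of bounded norm, and a
functional that is nonnegative on $\Sigma_k$ and at most $-2s^2$ at $M_W$.

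Regarded as a real linear function on $\CC^{d-1}$, the function $H$ has the
form $H(z)=\sum_{j=1}^{d-1}(z_jT_j+\bar z_jT_j^*)$, where
$T_j:=(X_{2j-1}-iX_{2j})/2$. Since
$T_jT_j^*+T_j^*T_j=(X_{2j-1}^2+X_{2j}^2)/2$, relation \eqref{E3.1} gives
$\|\sum_jT_jT_j^*\|\le N/L\le2^{116}$. Define $W$ by
\[
M_W(y)=\big(s^2|y_0|^2+|y'|^2\big)I-2sH(\bar y_0y').
\]
By \eqref{E3.1}, $M_W(y)\succeq(s|y_0|-|y'|)^2I$, so $W$ is block positive.
As a $d\times d$ block matrix, $W$ has diagonal $(s^2I,I,\ldots,I)$. Its
other nonzero blocks form the row $-2s(T_1,\ldots,T_{d-1})$ and the adjoint
column. Thus $\|W\|\le1+2^{58}\le2^{59}$, and
\begin{equation}\label{E5.2}
2^{-60}W\in\WW.
\end{equation}

For a continuous Hermitian matrix function $F$ on $\Sp$, put
\[
\Lambda(F):=\int_S\tau\big((\mu(u)+I)F(Y(su))\big)\,d\sa(u)
+\int_\R\int_S\tau\big(F(Y(stu))\big)\,d\sa(u)\,d\nu(t).
\]
This functional has the following properties:
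\begin{itemize}
\item[(P1)] $\Lambda(I)=3$.
\item[(P2)] $\Lambda(F)\ge0$ for all $F\in\Sigma_k$.
\item[(P3)] $\Lambda(M_W)\le-2s^2$.
\end{itemize}
Property (P1) follows from \eqref{E3.2}.

To prove (P2), let $g\in\PP_k^m$. In the notation of Lemma \ref{L2.6},
\begin{equation}\label{E5.3}
m\Lambda(gg^*)=\int_Sg_s^*\mu g_s\,d\sa+\|g_s\|_2^2
+\int_\R\|g_{st}\|_2^2\,d\nu(t).
\end{equation}
Write $g_s=p+q$ with $p=\Pi_Lg_s$, and put $B:=2^{43L}$. By \eqref{E3.3} and
\eqref{E3.1},
\begin{align*}
\int_Sg_s^*\mu g_s\,d\sa
&\ge-\tfrac12\|p\|_2^2-2B\|p\|_2\|q\|_2-B\|q\|_2^2\\
&\ge-\|p\|_2^2-3B^2\|q\|_2^2.
\end{align*}
Here $\|p\|_2\le\|g_s\|_2$. Since $ks=2^{-48}L$, estimate \eqref{E2.4} gives
\[
3B^2\|q\|_2^2\le12\cdot2^{-48}L\Big(\frac9{32}\Big)^{2L}
\int_\R\|g_{st}\|_2^2\,d\nu(t)\le\int_\R\|g_{st}\|_2^2\,d\nu(t).
\]
So \eqref{E5.3} is nonnegative, and (P2) holds.

To prove (P3), note that
\[
M_W(Y(\theta u))=(s^2\cos^2\theta+\sin^2\theta)I-s\sin(2\theta)H(u),
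\qquad\int_SH\,d\sa=0.
\]
Using \eqref{E3.2}, \eqref{E2.3}, and the inequality $\sin2s\ge8s/5$ for
$0<s\le1/2$, we obtain
\[
\Lambda(M_W)\le4s^2-5s\sin2s+s^2+\tfrac34s^2\le-2s^2.
\]

Finally, \eqref{E5.2} and Lemma \ref{L2.1}(c) show that
$2^{-60}M_W+\de_{k,m,d}I\in\Sigma_k$. Applying $\Lambda$ and using
(P1)--(P3), we get
\[
\de_{k,m,d}\ge\frac{2^{-59}}3\,s^2=\frac{2^{-155}}3\cdot\frac{L^2}{k^2}.
\]
Since $L\ge2^{-116}N\ge2^{-116}d$, this proves \eqref{E5.1} and the
theorem.\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AGZ} G. W. Anderson, A. Guionnet, O. Zeitouni, An Introduction to
Random Matrices, Cambridge Univ. Press, Cambridge, 2010.

\bibitem{BS} L. Baldi, L. Slot, Degree bounds for Putinar's
Positivstellensatz on the hypercube, SIAM J. Appl. Algebra Geom.
\textbf{8} (2024), 1--25.

\bibitem{BHK} B. Barak, S. Hopkins, J. Kelner, P. K. Kothari, A. Moitra,
A. Potechin, A nearly tight sum-of-squares lower bound for the planted
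clique problem, SIAM J. Comput. \textbf{48} (2019), 687--735.

\bibitem{BO} N. P. Brown, N. Ozawa, $C^*$-Algebras and Finite-Dimensional
Approximations, Amer. Math. Soc., Providence, 2008.

\bibitem{CKMR} M. Christandl, R. K\"onig, G. Mitchison, R. Renner,
One-and-a-half quantum de Finetti theorems, Comm. Math. Phys.
\textbf{273} (2007), 473--498.

\bibitem{DPS} A. C. Doherty, P. A. Parrilo, F. M. Spedalieri, Complete
family of separability criteria, Phys. Rev. A \textbf{69} (2004), 022308.

\bibitem{FF} K. Fang, H. Fawzi, The sum-of-squares hierarchy on the sphere
and applications in quantum information theory, Math. Program.
\textbf{190} (2021), 331--360.

\bibitem{F} H. Fawzi, The set of separable states has no finite semidefinite
representation except in dimension $3\times2$, Comm. Math. Phys.
\textbf{386} (2021), 1319--1335.

\bibitem{G} M. I. Ganzburg, Sharp constants of approximation theory. V. An
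asymptotic equality related to polynomials with given Newton polyhedra,
arXiv preprint, July 2020.

\bibitem{GN} J. Gouveia, T. Netzer, Positive polynomials and projections of
spectrahedra, SIAM J. Optim. \textbf{21} (2011), 960--976.

\bibitem{HT} U. Haagerup, S. Thorbj{\o}rnsen, A new application of random
matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group, Ann. of
Math. \textbf{162} (2005), 711--775.

\bibitem{HNW} A. W. Harrow, A. Natarajan, X. Wu, Limitations of semidefinite
programs for separable states and entangled games, Comm. Math. Phys.
\textbf{366} (2019), 423--468.

\bibitem{HHH} M. Horodecki, P. Horodecki, R. Horodecki, Separability of
mixed states: necessary and sufficient conditions, Phys. Lett. A
\textbf{223} (1996), 1--8.

\bibitem{LS} M. Laurent, L. Slot, An overview of convergence rates for sum
of squares hierarchies in polynomial optimization, arXiv:2408.04417.

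\bibitem{NOP} M. Navascu\'es, M. Owari, M. B. Plenio, Power of symmetric
extensions for entanglement detection, Phys. Rev. A \textbf{80} (2009),
052306.

\bibitem{Re} B. Reznick, On the absence of uniform denominators in Hilbert's
17th problem, Proc. Amer. Math. Soc. \textbf{133} (2005), 2829--2834.

\bibitem{RR} M. Rosenblum, J. Rovnyak, Hardy Classes and Operator Theory,
Oxford Univ. Press, New York, 1985.

\bibitem{St} G. Stengle, Complexity estimates for the Schm\"udgen
Positivstellensatz, J. Complexity \textbf{12} (1996), 167--174.

\bibitem{Sz} G. Szeg\H{o}, Orthogonal Polynomials, fourth ed., Amer. Math.
Soc., Providence, 1975.

\bibitem{TB} A. Taveira Blomenhofer, S. Gribling, D. Henrion, M. Korda,
P. Kumar, V. Magron, L. Slot, L. F. Vargas, J. Vera, Optimal degree bounds
for sum-of-squares representations, arXiv:2610.24638.

\bibitem{VDN} D. V. Voiculescu, K. J. Dykema, A. Nica, Free Random
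Variables, Amer. Math. Soc., Providence, 1992.

\end{thebibliography}
\end{document}
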